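\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllry}[thrm]{Corollary}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ov}{\overline}
\newcommand{\la}{\lessapprox}
\allowdisplaybreaks

\begin{document}
\title[Bombieri--Vinogradov for a majority of moduli]{The Bombieri--Vinogradov theorem beyond $x^{1/2}$ for a majority of moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Bombieri--Vinogradov theorem, with its supremum over all residue classes and its arbitrary logarithmic saving, holds for moduli up to $x^{1/2+\delta}$ which have a divisor between $x^{1/10+\epsilon}$ and $x^{1/7-\epsilon}$ and two small prime factors of a kind that nearly all integers possess. For small $\delta$ these make up more than $58\%$ of all moduli.
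\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Write
\[
E(x;d):=\sup_{(a,d)=1}\Bigl|\pi(x;d,a)-\frac{\pi(x)}{\phi(d)}\Bigr|.
\]
By the theorem of Bombieri and Vinogradov, if $B$ is large in terms of $A$ then
\begin{equation}\label{eq:BV}
\sum_{d\le x^{1/2}/(\log x)^B}E(x;d)\ll_A\frac{x}{(\log x)^A}.
\end{equation}
Elliott and Halberstam conjectured that the sum may be taken up to $x^{1-\epsilon}$, but no exponent larger than $1/2$ is known.

Most results for larger moduli give up the supremum over $a$. The works of Fouvry--Iwaniec \cite{FI}, Bombieri--Friedlander--Iwaniec \cite{BFI1,BFI3}, Maynard \cite{May1} and Pascadi \cite{Pascadi} concern a fixed residue class. Those of Zhang \cite{Zhang}, Polymath \cite{Polymath} and Stadlmann \cite{Sta1,Sta2} concern moduli with a large smooth factor, and require the residue classes to be compatible under the Chinese Remainder Theorem.

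The closest work to ours is that of Maynard \cite{May3}, whose main theorem keeps the supremum. For $Q_1=x^{1/10-3\delta}(\log x)^{-B}$ and $Q_1Q_2=x^{1/2+\delta}$ it gives
\begin{equation}\label{eq:May}
\sum_{q_1\sim Q_1}\sum_{q_2\sim Q_2}E(x;q_1q_2)\ll(\delta+o(1))\pi(x).
\end{equation}
This saves only a constant factor over the trivial bound, and the size of $q_1$ is prescribed. His second theorem saves any power of $\log x$ for certain moduli $q_1q_2q_3$, but does not let the class modulo $q_1q_2$ vary with $q_3$. His third has both the supremum and the strong error term, but replaces the primes by a minorant.

We obtain the supremum and the strong error term together, for the primes themselves. Apart from two small primes, we need only one factor of the modulus, and it may lie anywhere in a range of power length.

\begin{thrm}[Uniform equidistribution with strong error term]\label{thrm:Main}
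There is an absolute constant $C$ with the following property. Let $\delta,A>0$, and let $\mathcal{D}(x,\delta)$ be the set of $d\le x^{1/2+\delta}$ which can be written as $d=qrst$ with $s,t$ prime and
\[
x^{C\delta}\le s\le t^{1/C},\qquad x^{1/10+C\delta}\le r\le \frac{x^{1/7}}{t^{C}}.
\]
Then
\[
\sum_{d\in\mathcal{D}(x,\delta)}\sup_{(a,d)=1}\Bigl|\pi(x;d,a)-\frac{\pi(x)}{\phi(d)}\Bigr|\ll_{A,\delta}\frac{x}{(\log x)^A}.
\]
\end{thrm}

Nothing is assumed about the factorization of $q$ or $r$; both may be prime. When $\delta$ is small, nearly all integers have suitable factors $s,t$. This gives the following statement in the setting of \eqref{eq:May}.

\begin{crllry}[Moduli with two factors]\label{crllry:Two}
Let $\epsilon,A>0$ and $0<\delta<1/10$, and let $x$ be large in terms of $\epsilon,\delta$. Suppose that $Q_1Q_2=x^{1/2+\delta}$ and
\[
x^{1/10+\epsilon}\le Q_1\le x^{1/7-\epsilon}.
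\]
Then there is a set $\mathcal{B}$ of $O_\epsilon(\delta^2\log(1/\delta)Q_1Q_2)$ pairs such that
\[
\sum_{\substack{q_1\sim Q_1,\ q_2\sim Q_2\\ (q_1,q_2)\notin\mathcal{B}}}E(x;q_1q_2)\ll_{A,\delta}\frac{x}{(\log x)^A}.
\]
The sum over all pairs is $\ll_\epsilon\delta^2\log(1/\delta)\pi(x)$.
\end{crllry}

The range for $r$ is wide enough to capture most integers.

\begin{crllry}[A majority of moduli]\label{crllry:Majority}
If $\delta>0$ is sufficiently small and $x$ is large, then $\#\mathcal{D}(x,\delta)\ge0.581x^{1/2+\delta}$. In particular, given $A>0$, for large $x$ at least $58\%$ of the moduli $d\le x^{1/2+\delta}$ satisfy
\[
\pi(x;d,a)=\Bigl(1+O\bigl((\log x)^{-A}\bigr)\Bigr)\frac{\pi(x)}{\phi(d)}\qquad\text{for every $a$ coprime to $d$.}
\]
\end{crllry}

\begin{rmk}
One would like \eqref{eq:BV} for all $d\le x^{1/2+\delta}$, and we do not prove this. Theorem \ref{thrm:Main} says nothing about moduli with a prime factor above $x^{2/5}$. It also omits the moduli which lack the primes $s,t$, so it does not formally contain the theorems of \cite{May3}. We have not computed $C$, and the admissible $\delta$ is very small.
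\end{rmk}

\section{Outline}

Heath-Brown's identity and the ternary divisor estimate of \cite{May3} reduce the problem to convolutions $\alpha*\beta$ of lengths $N$ and $M\approx x/N$, with $N$ between about $x^{2/5}$ and $x^{1/2}$. As in \cite{BFI1,Zhang,May3}, we fix the large factor $q$ and apply Cauchy--Schwarz in the longer variable $m$. Maynard then removes the coefficients $\alpha_n$ by two more applications of Cauchy--Schwarz and completes the resulting sums. This needs the rest of the modulus to be below $x^{1/10}$, and it breaks down near $N=x^{1/2}$. Applied with the factor $t$, it covers roughly $x^{1/2}/t<N<x^{1/2-4\delta}$. We give a new argument on each side of this range.

Suppose that $N<x^{1/2}/t$. We compare moduli $qks$ and $qk't$ in which $k,k'$ are fixed and only the small primes $s,t$ vary. The relevant $m$ lie on a two-dimensional grid. The progressions modulo $qks$ run along its rows and those modulo $qk't$ along its columns. Their incidence matrix splits into blocks whose size is a power of $st$, however large $k$ and $k'$ are. Because $t$ is much larger than $s$, the norm of a block is controlled by cycles which involve two values of $s$ and four values of $t$, and an arbitrarily small power saving suffices when counting them. We obtain this saving in Lemma \ref{lmm:Indep} from a box norm inequality in the style of Gowers \cite{Gowers} and Weil's bound. The exponent $1/7$ arises there.

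Suppose now that $N\approx x^{1/2}$, and let $a_\varrho$ be the class modulo $q\varrho$. The square produces the congruence $n\ov{a_\varrho}\equiv n'\ov{a_{\varrho'}}\Mod q$. Instead of fixing this common value, as in \cite{May3}, we fix the common value of $na_{\varrho'}$ and $n'a_\varrho$. This pairs each $n$ with the other modulus, and the resulting matrix can be bounded through the trace of its sixth power. The device is suggested by Chung's argument \cite{Chung} for finding even cycles in dense subgraphs of the hypercube.

\section{Notation}

The letters $p,s,t$ always denote primes, $n\sim N$ means $N<n\le2N$, and $e(y)=e^{2\pi iy}$. A bar over a residue denotes its inverse. We write $\{y\}$ for the fractional part of a real number $y$ and $\|y\|$ for its distance to $\Z$.

We regard $\delta$ as fixed and put $H:=x^\delta$. The notation $X\la Y$ means $X\ll H^{O(1)}Y$, where the exponent is absolute and in particular independent of $C$. We write $X\approx Y$ if $X\la Y\la X$. Thus logarithms and divisor functions are $\la1$. We take $C$ large compared with all these exponents, and put
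\[
G:=H^{C/3}.
\]

For a matrix $B$, let $\|B\|$ be the operator norm, and let $\|B\|_\square$ be the supremum of $|\sum_{i,j}f_if'_jB_{ij}|$ over $1$-bounded $f,f'$. We fix a smooth even function $\psi\ge0$ supported on $[-4,4]$, with $\psi\ge1$ on $[-1,1]$ and $\widehat\psi\ge0$.

\section{Main propositions}

Throughout we assume that
\begin{equation}\label{eq:Sizes}
G^2\le S\le T^{2/C},\qquad x^{1/10}G^2\le R\le x^{1/7}T^{-C},\qquad MN\approx x.
\end{equation}
Given $1$-bounded sequences $\alpha_n,\beta_m$ and a prime $s\mid d$, define
\[
\Theta(d,s):=\sup_{\substack{(ab,d)=1\\ a\equiv b\Mod{d/s}}}\Bigl|\sum_{n\le N}\sum_{m\le M}\alpha_n\beta_m\bigl(\one_{nm\equiv a\Mod d}-\one_{nm\equiv b\Mod d}\bigr)\Bigr|.
\]
Our two new estimates hold for each individual $q$. They are proved in Sections \ref{sec:Main} and \ref{sec:Bal}.

\begin{prpstn}[Main Type II estimate]\label{prpstn:Main}
Let $qRST\approx x^{1/2}$, where the square-full part of $q$ is at most $H$. If $x^{2/5}\la N\la x^{1/2}/T$, then
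\[
\sum_{\substack{r\sim R,\ s\sim S,\ t\sim T\\ rst\text{ square-free},\ (rst,q)=1}}\Theta(qrst,s)\la\frac{x}{qG^{1/2}}.
\]
\end{prpstn}

\begin{prpstn}[Type II estimate near $x^{1/2}$]\label{prpstn:Bal}
If $qST\approx x^{1/2}$ and $N\approx x^{1/2}$, then
\[
\sum_{\substack{s\sim S,\ t\sim T\\ (st,q)=1}}\Theta(qst,s)\la\frac{x}{qS^{1/24}}.
\]
\end{prpstn}

Proposition \ref{prpstn:Bal} treats the range of $N$ left open in the remark at the end of \cite[\S12]{May3}. It does not use the factor $r$.

\section{Preparatory lemmas}

Here we state the results that we quote. Put
\[
\Delta(f;d,a):=\sum_{n\equiv a\Mod d}f(n)-\frac1{\phi(d)}\sum_{(n,d)=1}f(n),\qquad \Delta^*(f;d):=\sup_{(a,d)=1}|\Delta(f;d,a)|.
\]
A \emph{sequence at scale $N$} is one supported on $n\sim N$ and bounded by $\tau(n)^{O(1)}$. Such a sequence $\alpha$ is \emph{Siegel--Walfisz} if $\Delta^*(\alpha\one_{(\cdot,k)=1};d)\ll_A\tau(k)^{O(1)}N(\log N)^{-A}$ for all $d,k,A$. It is \emph{smooth} if it equals $w(n/N)$, where $w$ is supported on $[1,2]$ and $\|w^{(j)}\|_\infty\ll((j+1)\log X)^{O(j)}$ for all $j\ge0$. In each convolution below, the product of the scales is $\asymp X$.

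\begin{lmm}[Decomposition of the primes]\label{lmm:HB}
Let $1/10<\sigma<1/2$ and $B>0$. Then $\Lambda\one_{(X,2X]}$ is the sum of a function $f_0(n)\ll\tau(n)^{O(1)}\log X$, supported within $O(X/(\log X)^B)$ of $X$ or $2X$, and a linear combination of convolutions, the absolute values of whose coefficients sum to $(\log X)^{O_B(1)}$. Each convolution has one of the following forms:
\begin{enumerate}
\item[(I)] $\beta*w$, with $w$ smooth at a scale $\gg X^{1/2+\sigma}$;
\item[(II)] $\alpha*\beta$, with $\alpha$ Siegel--Walfisz at a scale $X^{1/2-\sigma}\ll N\ll X^{1/2}$;
\item[(III)] $\beta*w_1*w_2*w_3$, with the $w_i$ smooth and $\beta$ at a scale $\ll X^{1/10}$.
\end{enumerate}
\end{lmm}
\begin{proof}
This is derived from Heath-Brown's identity in \cite[\S3]{Polymath}. We use a Gevrey partition of unity, as in \cite[Lemma 6.3]{May3}, to get the stated derivative bounds. In case (III) the product of any two of the smooth scales is $\gg X^{1/2+\sigma}$, which gives the bound for the scale of $\beta$.
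\end{proof}

\begin{lmm}[Known estimates for convolutions]\label{lmm:Known}
Let $A>0$, let $B$ be sufficiently large, and put $\mathcal{L}=(\log X)^B$. Let $\alpha$ be Siegel--Walfisz at scale $N$, let $\beta$ be at scale $M$, and let $w_1,w_2,w_3$ be smooth. Write $Q_1Q_2=X^{1/2+\delta'}$, where $\delta'$ may be negative. Each of the following sums is $O_A(X/(\log X)^A)$:
\begin{enumerate}
\item $\sum_{d\le X^{1/2}/\mathcal{L}}\Delta^*(\alpha*\beta;d)$, provided that $X^{1/3}\le N\le X^{2/3}$;
\item $\sum_{q_1\sim Q_1}\sum_{q_2\sim Q_2}\Delta^*(\alpha*\beta;q_1q_2)$, provided that
\[
X^{6\delta'}\mathcal{L}\le Q_2\le X^{1/10-3\delta'}/\mathcal{L},\qquad Q_1X^{2\delta'}\mathcal{L}\le N\le X^{1/2-3\delta'}/\mathcal{L};
\]
\item $\sum_{q_1\sim Q_1}\sum_{q_2\sim Q_2}\Delta^*(\beta*w_1*w_2*w_3;q_1q_2)$, provided that
\[
M\mathcal{L}<\min\bigl(Q_2X^{-4\delta'},\,Q_1^{1/2}X^{-2\delta'}\bigr).
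\]
\end{enumerate}
\end{lmm}
\begin{proof}
These are \cite[Theorem 0]{BFI1}, \cite[Proposition 5.1]{May3} and \cite[Proposition 5.4]{May3}.
\end{proof}

\section{Proof of Theorem \ref{thrm:Main}}

\begin{proof}[Proof assuming Propositions \ref{prpstn:Main} and \ref{prpstn:Bal}]
We may suppose that $\mathcal{D}(x,\delta)$ is non-empty, so $\delta\le C^{-3}$. By \eqref{eq:BV} we may discard the moduli $d\le x^{1/2}/(\log x)^B$. The moduli with square-full part greater than $H$ trivially contribute $x^{1+o(1)}H^{-1/2}$, and we discard these too.

For each remaining $d$ fix one factorization $qrst$, and transfer from $r$ to $q$ all primes whose square divides $d$. This shrinks $r$ by a factor at most $H$. Now $rst$ is square-free and coprime to $q$. We restrict to $q\sim Q$, $r\sim R$, $s\sim S$, $t\sim T$. Then $QRST\approx x^{1/2}$, and $R,S,T$ satisfy \eqref{eq:Sizes}.

By partial summation and dyadic subdivision, it is enough to save an arbitrary power of $\log x$ in $\sum_d\Delta^*(\Lambda\one_{(X,2X]};d)$ for $x/(\log x)^{A+2}\le X\le x$. Apply Lemma \ref{lmm:HB} with $\sigma=1/10+\delta$ and $B$ large. Shiu's theorem \cite{Shiu} disposes of $f_0$. For a term of type (I), summing over the smooth variable gives $\Delta^*\ll x^{2/5}$, which is enough. For type (III) we use Lemma \ref{lmm:Known}(3) with $q_1=qst$ and $q_2=r$.

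Let $f=\alpha*\beta$ be of type (II). If $x^{1/2}H^4/T\le N\le x^{1/2}/H^4$, we use Lemma \ref{lmm:Known}(2) with $q_1=qrs$ and $q_2=t$. Otherwise we use the identity
\[
\Delta(f;d,a)=\frac{\Delta(f\one_{(\cdot,s)=1};d/s,a)}{\phi(s)}+\frac1{\phi(s)}\sum_b\sum_nf(n)\bigl(\one_{n\equiv a\Mod d}-\one_{n\equiv b\Mod d}\bigr),
\]
where $b$ runs over the $\phi(s)$ reduced classes modulo $d$ congruent to $a$ modulo $d/s$. Since $d/s\le x^{1/2}/H$, the first term is handled for each $s$ by Lemma \ref{lmm:Known}(1). The second term is $\la\Theta(d,s)$, once $\alpha$ and $\beta$ are normalized to be $1$-bounded. If $N<x^{1/2}H^4/T$ we apply Proposition \ref{prpstn:Main}. If $N>x^{1/2}/H^4$ we apply Proposition \ref{prpstn:Bal} with $qr$ in place of $q$. In both cases the sum over $d$ is $\la xG^{-1/12}$, and this is $O(x/H)$ when $C$ is large.
\end{proof}

\section{Proof of Corollaries \ref{crllry:Two} and \ref{crllry:Majority}}

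Fix a small $\epsilon>0$ and put $z_1=x^{C\delta}$, $z_2=x^{\epsilon/(2C)}$. We may assume that $\delta$ is small in terms of $\epsilon$. Call $d$ \emph{good} if it has prime factors $s,t$ with $z_1\le s$ and $s^C\le t\le z_2$. If $d\le x^{1/2+\delta}$ is good and has a divisor $f\in[x^{1/10+\epsilon},x^{1/7-\epsilon/2}]$, then $d\in\mathcal{D}(x,\delta)$, as we see by taking $r=f/(f,st)$.

If $d$ is not good, then either it has no prime factor in $[z_1,z_2]$, or it has a prime factor $s\in[z_1,z_2]$ and none in $[z_1,s)\cup[s^C,z_2]$. In each case $\prod(1-1/p)\ll_\epsilon\delta$, the product being over the excluded primes. By Shiu's theorem, summed over $s$, the proportion of integers which are not good is $O_\epsilon(\delta\log(1/\delta))$.

\begin{proof}[Proof of Corollary \ref{crllry:Two}]
Use the above with $2\delta$ in place of $\delta$, and let $\mathcal{B}$ consist of the pairs for which $q_1q_2$ is not good. Both $q_1$ and $q_2$ must avoid the excluded primes, so the same argument gives
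\[
\sum_{(q_1,q_2)\in\mathcal{B}}\frac1{\phi(q_1)\phi(q_2)}\ll_\epsilon\delta^2\log(1/\delta).
\]
This bounds $\#\mathcal{B}$ and, by the Brun--Titchmarsh theorem, the contribution of $\mathcal{B}$. The other pairs contribute at most $\sum_{d\in\mathcal{D}(x,2\delta)}\tau(d)E(x;d)$. This is acceptable by Cauchy--Schwarz, the trivial bound and Theorem \ref{thrm:Main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{crllry:Majority}]
Let $X=x^{1/2+\delta}$, let $(a,b)$ be close to $(1/5,2/7)$, and put $w=b-a$. It suffices to show that at most $0.4185X$ integers $d\le X$ have no divisor in $[X^a,X^b]$. We use Buchstab's asymptotic $(\omega(u)+o(1))Y/\log y$ for the number of integers up to $Y=y^u$ with no prime factor up to $y$ \cite[Theorem 7.11]{MV}. We have $\omega(u)\le0.5672$ for $u\ge2$. Indeed, this holds on $[2,3]$, where $u\omega(u)=1+\log(u-1)$, and it propagates through the equation $(u\omega(u))'=\omega(u-1)$.

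Write such a $d$ as $d_0d_1d_2$, where the prime factors of $d_0,d_1,d_2$ lie in $[2,X^w]$, $(X^w,X^b]$ and $(X^b,X]$ respectively. If $f\mid d_1$ and $f<X^a$ then $fd_0<X^a$, as we see by inserting the primes of $d_0$ one at a time. If $d_1>X^b$, let $X^a>p_1\ge p_2\ge\cdots$ be its prime factors. There are three cases:
\begin{itemize}
\item $d_0d_1<X^a$;
\item $p_1p_2>X^b$ and $d_0<X^a/p_1$;
\item $p_1p_2<X^a$, so that $p_1,p_2,p_3\in(X^w,X^{a-w})$ and $d_0<X^{a-2w}$.
\end{itemize}
We count the remaining cofactor by Buchstab's asymptotic, with $y=X^b$ in the first case and $y=X^w$ in the others. The proportion of such $d$ is at most
\[
0.5672\Bigl(\frac ab+\frac1w\int_{b/2}^a(a-u)\log\Bigl(\frac u{b-u}\Bigr)\frac{du}u+\frac{a-2w}{6w}\log^3\Bigl(\frac{a-w}w\Bigr)\Bigr)+o(1).
\]
In the integral, $\log(u/(b-u))\le(2u-b)/\sqrt{u(b-u)}$ and $u\sqrt{u(b-u)}\ge b^2/4$. Hence the integral is at most $4(a-b/2)^3/(3b^2)$. At $(a,b)=(1/5,2/7)$ the bound becomes $0.5672(0.7+8/225+0.00133)<0.418$, and the claim follows by continuity. The last assertion of the corollary then follows from Theorem \ref{thrm:Main}.
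\end{proof}

\section{Further preparatory lemmas}

We use Weil's bound in two forms \cite[Chapter 11]{IK}, \cite[\S4]{Polymath}. First, $\sum_ve(f(v)/p)\ll p^{1/2}$ for a non-constant rational function $f$ over $\mathbb{F}_p$ with at most five poles, all simple (a pole at infinity included). Second, the Kloosterman sum satisfies $|S(m,n;q)|\le\tau(q)(m,q)^{1/2}q^{1/2}$.

\begin{lmm}[Triples of inverses]\label{lmm:Triples}
Let $\varrho$ be square-free and $D,K\ge1$. Consider residues $n,w\Mod\varrho$ and integers $|h_i|\le D$, $|j_i|\le K$, such that $0,h_1,h_2$ are distinct, $0,j_1,j_2$ are distinct, and $(wn(n+h_1)(n+h_2),\varrho)=1$. The number of these satisfying
\[
\ov{n+h_i}-\ov n\equiv j_iw\Mod\varrho\qquad(i=1,2)
\]
is $O(\tau(\varrho)^3D^2K^2)$.
\end{lmm}
\begin{proof}
Let $e_1,e_2,e_3$ be the greatest common divisors of $\varrho$ with the pairs $(h_1,j_1)$, $(h_2,j_2)$, $(h_1-h_2,j_1-j_2)$. Let $p\mid\varrho$. If there is a solution, then $p$ divides both entries of each pair or neither.

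If $p\nmid e_1e_2e_3$, eliminating $w$ gives $h_1j_2(n+h_2)\equiv h_2j_1(n+h_1)\Mod p$. The constant term $h_1h_2(j_2-j_1)$ is non-zero, so there is at most one $(n,w)$ modulo $p$. If $p$ divides exactly one $e_l$, then $n$ determines $w$. Otherwise $p$ divides all three. So there are at most $e_1e_2e_3$ choices of $(n,w)$.

Any two of the pairs determine the third, and all their entries are non-zero. Using the two largest $e_l$, we see that there are $O(D^2K^2/(e_1e_2e_3))$ choices of the $h_i,j_i$ for given $e_1,e_2,e_3$.
\end{proof}

\begin{lmm}[Independence]\label{lmm:Indep}
There is an absolute constant $C_1$ such that the following holds. Let $q,K,L,P$ be positive integers, with $P\ge2$, with $\tau(q)\le P^{1/5}$, with the square-full part of $q$ at most $P$, and with
\[
q\ge P^{C_1}\min\bigl(K^4L,\ K^3L+K^2L^3\bigr).
\]
Let $\vartheta\in\mathbb{Q}\setminus\Z$ have denominator at most $P$ and coprime to $q$, and let $c,\lambda_1,\dots,\lambda_6$ be coprime to $q$. Let $z(v)\in[0,q)$ be congruent to $c\ov v\Mod q$, and put
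\[
\zeta(v)=\lfloor Lz(v)/q\rfloor,\qquad \xi_l(v)=\lfloor K\{\lambda_lv/q\}\rfloor.
\]
Then for all $1$-bounded functions $F,F_1,\dots,F_4$,
\[
\Sigma:=\frac1{qL}\sum_{\substack{v\Mod q\\(v,q)=1}}\sum_{0\le i<L}e(\vartheta z(v))F(\xi_5(v),\xi_6(v),i)\prod_{l=1}^4F_l(\xi_l(v),i+\zeta(v))\ll P^{-1/5}.
\]
\end{lmm}
\begin{proof}
Put $J=1$ if the minimum is $K^4L$, and $J=2$ otherwise.

\emph{Step 1: removing $F_1,\dots,F_4$.} Split $\{1,2,3,4\}$ into $J$ groups of size $n=4/J$, indexed by $\mu$. Take $l_0$ in the $\mu$th group. By Dirichlet's theorem there is $1\le y\le(KP^2)^{n-1}$ with $\|\lambda_l\ov{\lambda_{l_0}}y/q\|\le1/(KP^2)$ for the other $l$ in the group. This also holds for $l=l_0$, since $q\ge(KP^2)^n$. Put $w_\mu=\ov{\lambda_{l_0}}y$. Then $(w_\mu,q)\le(KP^2)^{n-1}$. For $l$ in the group and $1\le h\le P$, we have $\xi_l(v+hw_\mu)=\xi_l(v)$ for all but $O(q/P)$ residues $v$.

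Extend $F$ by zero to $i\notin[0,L)$, substitute $j=i+\zeta(v)\in[0,2L)$, and put
\[
\Psi_j(v)=\one_{(v,q)=1}e(\vartheta z(v))F(\xi_5(v),\xi_6(v),j-\zeta(v)).
\]
Replace $v$ by $v+\sum_\mu h_\mu w_\mu$ and average over $h\in[1,P]^J$. At the cost of an error $O(1/P)$, the factors $F_l$ in the $\mu$th group do not depend on $h_\mu$. So $J$ applications of Cauchy--Schwarz give
\begin{equation}\label{eq:Box}
|\Sigma|^{2^J}\ll\frac1P+\frac1{P^{2J}}\sum_{h,h'\in[1,P]^J}\Bigl|\frac1{qL}\sum_{v\Mod q}\sum_{j\in\Z}\prod_{\omega\in\{0,1\}^J}\mathcal{C}^{|\omega|}\Psi_j(v+\omega\cdot u)\Bigr|,
\end{equation}
where $u_\mu=(h_\mu-h'_\mu)w_\mu$ and $\mathcal{C}$ is complex conjugation.

Discard the terms with some $h_\mu=h'_\mu$. If $J=2$, discard also those for which the product $g_*$ of the primes $p\mid(q,u_1+u_2)$ with $p\nmid u_2$ exceeds $P$. Each such value of $g_*$ determines $h_2$ from $h_1,h_1',h_2'$, so the discarded terms contribute $O(\tau(q)/P)$. It remains to show that for the other $h,h'$ the expression in absolute values is $O(1/P)$. Note that
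\begin{equation}\label{eq:ugcd}
(u_\mu,q)\le K^{n-1}P^{7}.
\end{equation}

\emph{Step 2: Fourier expansion.} Let $v$ run over the residues for which every $v+\omega\cdot u$ is a unit, and put $z_\omega=z(v+\omega\cdot u)$ and $y_\omega=(z_\omega-z_0)/q$. Consider the point
\[
\mathbf{a}(v)=\Bigl(\frac{\lambda_5v}q,\ \frac{\lambda_6v}q;\ \frac{z_0}q,\ \frac{Lz_0}q;\ (y_\omega)_{\omega\ne0}\Bigr)\Mod1
\]
of a torus. We have
\[
y_\omega=\Bigl\{\frac{z_0}q+y_\omega\Bigr\}-\Bigl\{\frac{z_0}q\Bigr\},\qquad \zeta(v+\omega\cdot u)-\zeta(v)=\Bigl\lfloor\Bigl\{\frac{Lz_0}q\Bigr\}+Ly_\omega\Bigr\rfloor.
\]
The sum over $j$ depends on the values of $\zeta$ only through these differences. Therefore
\[
\frac1L\sum_j\prod_\omega\mathcal{C}^{|\omega|}\Psi_j(v+\omega\cdot u)=\Phi(\mathbf{a}(v))\,e\Bigl(\lfloor\vartheta q\rfloor\sum_\omega(-1)^{|\omega|}y_\omega\Bigr),
\]
where these formulae define a $1$-bounded function $\Phi$ on the whole torus, into which we have absorbed $e(\{\vartheta q\}\sum_\omega(-1)^{|\omega|}y_\omega)$.

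For all but $O(q/P)$ values of $v$, none of $K\lambda_l(v+\omega\cdot u)/q$, $z_\omega/q$, $Lz_\omega/q$ is within $2/P$ of an integer. For such $v$, the function $\Phi$ varies by $O(1/P)$ on the box around $\mathbf{a}(v)$ with half-widths $1/(KP)$, $1/P$, $1/(LP)$ in the three kinds of coordinate. With an acceptable error we may thus replace $\Phi$ by its Fej\'er mean of degrees $KP^2$, $P^2$, $LP^2$. By Cauchy--Schwarz and Parseval it now suffices to prove that
\begin{equation}\label{eq:Modes}
\sum_{\text{frequencies}}\Bigl|\sum_ve\Bigl(\frac{(\kappa_5\lambda_5+\kappa_6\lambda_6)v+c\sum_\omega m_\omega\ov{(v+\omega\cdot u)}}q\Bigr)\Bigr|^2\ll\frac{q^2}{P^2}.
\end{equation}
Here $|\kappa_5|,|\kappa_6|\le KP^2$, and $m_\omega=(-1)^{|\omega|}\vartheta q+O(LP^2)$ for $\omega\ne0$. Given these there are $O(P^4)$ frequencies, each of which determines $m_0$.

\emph{Step 3: Weil's bound.} Each term of \eqref{eq:Modes} is at most $P^{O(1)}qg$, where $g$ is the product of the primes exactly dividing $q$ modulo which the rational function vanishes. For a given $g\mid q$ there are $O(P^4(K+K^2/g))$ choices of $\kappa_5,\kappa_6$. Let $\mathcal{N}(g)$ be the number of choices of $(m_\omega)_{\omega\ne0}$. The left side of \eqref{eq:Modes} is then at most
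\begin{equation}\label{eq:Modes2}
P^{O(1)}q\bigl(K^2L^{2^J-1}+K\max_gg\mathcal{N}(g)\bigr).
\end{equation}
If $g_0\mid(q,m_\omega)$ with $\omega\ne0$, then $1/P\le\|\vartheta q/g_0\|\ll LP^2/g_0$. Hence, for any $g_0\mid q$, the number of $m_\omega$ divisible by $g_0$ is $O(LP^3/g_0)$.

If $J=1$, then $g/(g,u_1)$ divides $m_1$. By \eqref{eq:ugcd} we get $g\mathcal{N}(g)\le P^{O(1)}K^3L$.

If $J=2$, write $g=g_0g_1g_2g_{12}(g,g_*)$, where the primes of $g_1$, $g_2$, $g_{12}$ divide only $u_1$, only $u_2$, and both, respectively. Looking at the residue at $-u_1-u_2$ gives
\[
g_0\mid m_{11},\qquad g_1\mid m_{01}+m_{11},\qquad g_2\mid m_{10}+m_{11}.
\]
Since $g_\mu g_{12}\le KP^7$ by \eqref{eq:ugcd},
\[
g\mathcal{N}(g)\le P^{O(1)}Lg_{12}(g_1+L)(g_2+L)\le P^{O(1)}(K^2L+KL^3).
\]
In both cases \eqref{eq:Modes2} is at most $q^2P^{O(1)-C_1}$, which proves \eqref{eq:Modes}.
\end{proof}

\section{Main Type II estimate}\label{sec:Main}

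We prove Proposition \ref{prpstn:Main}. Put $V=RST$, $D=N/q$ and $K=\lfloor M/(qV)\rfloor$. The hypotheses give
\begin{equation}\label{eq:KD}
KD\approx V,\qquad T\la K\la x^{1/10},\qquad N<qV.
\end{equation}
For each triple $(r,s,t)$ write $\varrho=rst$, choose classes $a,b$ attaining the supremum in $\Theta$, and choose $|c|=1$ to remove the absolute value. By Cauchy--Schwarz it suffices to show that
\begin{equation}\label{eq:Target}
\sum_m\psi\Bigl(\frac mM\Bigr)\Bigl|\sum_{r,s,t}c\sum_{n\le N}\alpha_n\bigl(\one_{nm\equiv a\Mod{q\varrho}}-\one_{nm\equiv b\Mod{q\varrho}}\bigr)\Bigr|^2\la\frac{NV^2}G.
\end{equation}
Expanding the square gives a sum over pairs $\varrho=rst$, $\varrho'=r's't'$.

\begin{lmm}[Large common factors]\label{lmm:GCD}
The pairs with $(\varrho,\varrho')>G$ contribute $\la NV^2/G$ to \eqref{eq:Target}.
\end{lmm}
\begin{proof}
Take either of the two classes for $\varrho$, say $a$. Let $\mathcal{M}$ be the set of integers congruent to $a\ov n\Mod{q\varrho}$ for some $n\le N$; this $n$ is unique. Define $\mathcal{M}'$ similarly. We must bound $I=\#(\mathcal{M}\cap\mathcal{M}'\cap[-4M,4M])$.

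Let $f(m)$ count the $1\le j\le K$ with $m-jq\varrho'\in\mathcal{M}$, and let $f'(m)$ count those with $m-jq\varrho\in\mathcal{M}'$. Considering the points $m+jq\varrho'+j'q\varrho$ with $m\in\mathcal{M}\cap\mathcal{M}'$ shows that $K^2I\le\sum_{m\ll M}(f(m)^2+f'(m)^2)$. The function $f$ has period $q\varrho\asymp M/K$. So by symmetry we may replace $I$ by the number of solutions of
\[
a\ov{n_1}-a\ov{n_2}\equiv jq\varrho'\Mod{q\varrho},\qquad n_1,n_2\le N,\quad|j|\le K.
\]
Fix $\varrho$ and a divisor $\varrho_0>G$ of $\varrho$, and sum over multiples $\varrho'$ of $\varrho_0$. The terms with $j=0$ give $\la NV/\varrho_0$. If $j\ne0$ then $n_1\equiv n_2\Mod{q\varrho_0}$, and given $n_1,n_2$ there are $O(K)$ choices for the non-zero integer $j\varrho'$. These terms give $\la NK(1+D/\varrho_0)\la NV/G$. Summing over $\varrho$ and $\varrho_0$ completes the proof.
\end{proof}

Now fix $\varrho_0=(\varrho,\varrho')\le G$. Then $\varrho_0$ divides $r$ and $r'$. Put $k=rt/\varrho_0$ and $k'=r's'/\varrho_0$. After splitting into $O_\delta(1)$ cases, we may assume that $k$ determines $r,t$ and that $k'$ determines $r',s'$. From now on we write $q,R,V,D,t$ in place of $q\varrho_0,R/\varrho_0,V/\varrho_0,D/\varrho_0,t'$. The value of $K$ is unchanged, \eqref{eq:KD} still holds, and $R\ge x^{1/10}G$.

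In the first factor of the square we use
\[
\one_{nm\equiv a\Mod s}-\one_{nm\equiv b\Mod s}=\one_{s\nmid n}\Bigl(\one_{nm\equiv a\Mod s}-\frac1s\Bigr)-\one_{s\nmid n}\Bigl(\one_{nm\equiv b\Mod s}-\frac1s\Bigr).
\]
Since $S^{1/2}\ge G$ and $\sum\varrho_0^{-2}$ converges, \eqref{eq:Target} will follow from
\begin{equation}\label{eq:Target2}
\sum_{k\asymp RT}\sum_{k'\asymp RS}|\mathcal{T}(k,k')|\la\frac{NV^2}{S^{1/2}},
\end{equation}
where
\begin{multline*}
\mathcal{T}(k,k')=\sum_{s\sim S}\sum_{t\sim T}c_{k,s}c'_{k',t}\sum_{\substack{n,n'\le N\\ s\nmid n}}\alpha_n\ov{\alpha_{n'}}\sum_m\psi\Bigl(\frac mM\Bigr)\\
\times\one_{nm\equiv a\Mod{qk}}\Bigl(\one_{nm\equiv a\Mod s}-\frac1s\Bigr)\one_{n'm\equiv a'\Mod{qk't}}.
\end{multline*}
Here $c,c'$ are $1$-bounded, and $a=a_{k,s}$, $a'=a'_{k',t}$ are arbitrary reduced classes modulo $qks$ and $qk't$. In all sums it is understood that $kk'st$ is square-free and coprime to $q$.

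We next set up the blocks. Put $L=\lfloor R/K\rfloor$, so that
\[
L\ge1,\qquad L\asymp qkk'/M,\qquad D/L\approx ST.
\]
Let $v$ be a unit modulo $q$. For $\varrho=ks$ put $\lambda\equiv-a\ov\varrho\Mod q$ and $\xi_s(v)=\lfloor K\{\lambda v/q\}\rfloor$. For $0\le\xi<K$ define
\[
\mathcal{I}(\xi)=\Bigl[\frac{\xi\varrho}K,\frac{(\xi+1)\varrho}K+D\Bigr],\qquad\mathcal{U}_s(\xi)=\bigl\{a\ov{qn^*}\Mod\varrho:\ n^*\in\mathcal{I}(\xi),\ (n^*,\varrho)=1\bigr\}.
\]
These intervals have length $\approx D$, which is less than $\varrho$, and each residue modulo $\varrho$ meets $\la1$ of them. If $n\le N$ is coprime to $\varrho$ and $n\equiv av\Mod q$, then $n^*=\varrho\{\lambda v/q\}+n/q$ is an integer in $\mathcal{I}(\xi_s(v))$ with $qn^*\equiv n\Mod\varrho$. So the classes $a\ov n$ are distinct elements of $\mathcal{U}_s(\xi_s(v))$. Define $\xi'_t(v)$ and $\mathcal{U}'_t(\xi)$ in the same way from $k't$ and $a'$. These do not depend on $k$.

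Let $z=z(v)\in[0,q)$ be congruent to $\ov{kk'v}\Mod q$, and put $\zeta(v)=\lfloor Lz/q\rfloor$. Given an integer $h$, an integer $0\le i<L$ and a real $\eta\in[0,1]$, put $j=h-i-\zeta(v)$. We define a matrix $B$ as follows.
\begin{itemize}
\item A \emph{row with label $s$} is a pair $\ell=(b,y)$ with $b\in\mathcal{U}_s(\xi_s(v))$ and $y\in\Z$, such that $qk'y\equiv b\Mod k$ and $i\le Ly/k<i+1$. We put $\gamma_\ell\equiv b-qk'y\Mod s$.
\item A \emph{column with label $t$} is a pair $\ell'=(b',y')$ with $b'\in\mathcal{U}'_t(\xi'_t(v))$ and $y'\in\Z$, such that $qky'\equiv b'\Mod{k'}$ and $j+\eta\le Ly'/k'<j+\eta+1$. We put $\gamma_{\ell'}\equiv b'-qky'\Mod t$.
\item The entries are
\[
B(\ell,\ell')=\Bigl(\one_{qky'+kk'z\equiv\gamma_\ell\Mod s}-\frac1s\Bigr)\one_{qk'y+kk'z\equiv\gamma_{\ell'}\Mod t}.
\]
\end{itemize}
For fixed $h$ we use the normalized sum
\[
\E:=\frac1{R^2ST\,qL}\sum_{k,k'}\ \sum_{\substack{v\Mod q\\(v,q)=1}}\ \sum_{0\le i<L}\int_0^1d\eta,
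\]
which has total mass $O(1)$.

\begin{lmm}[Reduction to blocks]\label{lmm:Blocks}
If $\E\|B\|_\square\la S^{3/2}T^2$ for every $h$, then \eqref{eq:Target2} holds.
\end{lmm}
\begin{proof}
Each $m\equiv\ov v\Mod q$ can be written uniquely as
\[
m=qk'y+qky'+kk'z,\qquad0\le y<k,\quad y'\in\Z.
\]
If $|m|\le4M$ then $Ly/k+Ly'/k'+Lz/q\ll1$. So for each $\eta$ the terms of $\mathcal{T}(k,k')$ are distinct entries of the matrices $B$ with $h\ll1$, where $b=a\ov n$ and $b'=a'\ov{n'}$. Writing $\psi(m/M)=\int\widehat\psi(u)e(um/M)\,du$ splits the coefficient of each entry into a row factor and a column factor. Hence the left side of \eqref{eq:Target2} is $\la R^2ST\,qL\cdot S^{3/2}T^2\approx NV^2S^{-1/2}$.
\end{proof}

For residues $c\Mod s$ and $c'\Mod t$, let $\nu_{s,t}(c,c')$ be the number of rows with label $s$ such that $\gamma_\ell\equiv c$ and $qk'y\equiv c'$. Let $\nu'_{s,t}(c,c')$ be the number of columns with label $t$ such that $qky'\equiv c$ and $\gamma_{\ell'}\equiv c'$. Let $\mu_{s,t}(c')$ and $\mu'_t(c')$ be the sums of these over $c$.

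\begin{lmm}[Third moments]\label{lmm:Third}
We have
\[
\E\sum_{s,t}\sum_{c,c'}(\nu^3+\nu'^3)\la S^2T^2,\qquad\E\sum_{s,t}\sum_{c'}(\mu^3+\mu'^3)\la S^4T^2.
\]
\end{lmm}
\begin{proof}
If two distinct rows are counted by the same $\nu_{s,t}(c,c')$, then $y_1-y_2=lt$ with $0<|l|\ll K$, and $b_1-b_2\equiv lqk't\Mod{ks}$. Fix $k,s$, and sum over $k',t,i,c,c'$ and over the $K$ values of $\xi_s$. The sum of $\nu$ is $\la V^2$. The sum of $\nu(\nu-1)(\nu-2)$ is $\la D^2K^2\approx V^2$, by Lemma \ref{lmm:Triples} with $w\equiv\ov aq^2k't\Mod{ks}$, since each $w$ arises from $\la1$ pairs $k',t$. So the sum of $\nu^3$ is $\la V^2$.

There are $O(V)$ pairs $k,s$, and each value of $\xi_s$ comes from $O(q/K)$ values of $v$. The mean is therefore $\la V^3/(R^2STKL)\asymp S^2T^2$. The same argument applies to $\nu'$, because each $b'$ occurs in exactly one of $L$ consecutive blocks. The second bound follows from the first by H\"older's inequality.
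\end{proof}

Fix primes $s_1\ne s_2$ of size $S$ and a fraction $\theta$ with denominator exactly $s_1s_2$. For a function $\varphi$ on $\Z/t\Z$, let $Z_t[\varphi]$ be the matrix indexed by the rows $\ell_1$ with label $s_1$ and the rows $\ell_2$ with label $s_2$, with entries
\[
\varphi(qk'y_1+kk'z)\,\one_{y_1\equiv y_2\Mod t}\,\one_{\mu_{s_1,t}(qk'y_1)\le S^3}\,\one_{\mu_{s_2,t}(qk'y_2)\le S^3}.
\]
This is a direct sum of at most $t$ constant rectangles with sides at most $S^3$. Hence
\begin{equation}\label{eq:Zt}
\operatorname{rank}Z_t[\varphi]\le t,\qquad\|Z_t[\varphi]\|\le S^3\|\varphi\|_\infty,\qquad\|Z_t[\varphi]\|_\square\le tS^6\|\varphi\|_\infty.
\end{equation}
We put
\[
\varphi_t(c')=\one_{\mu'_t(c')\le S^5}\sum_{\substack{\ell'\text{ with label }t\\ \gamma_{\ell'}\equiv c'}}e(\theta y'),\qquad Z=\sum_tZ_t[\varphi_t].
\]
When $s_1,s_2$ are fixed, $\E$ is restricted to $(kk',s_1s_2)=1$.

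\begin{lmm}[Cauchy--Schwarz in the columns]\label{lmm:Cauchy}
If $\E\|Z\|_\square\la T^2$ for all $s_1,s_2,\theta$, then $\E\|B\|_\square\la S^{3/2}T^2$.
\end{lmm}
\begin{proof}
Form $\widetilde B$ from $B$ by replacing with zero the entries for which $\mu_{s,t}(qk'y)>S^3$ or $\mu'_t(\gamma_{\ell'})>S^5$. The non-zero entries with labels $s,t$ lie in rectangles of size $\mu_{s,t}(c')\times\mu'_t(c'+kk'z)$. So at most $S^{-3}\sum\mu\mu'(\mu+\mu')$ entries change, and this has mean $\la ST^2$ by Lemma \ref{lmm:Third}.

The mean number of columns is $\la TD/L\approx ST^2$. By Cauchy--Schwarz it thus suffices to show that
\[
\E\sup_{|f_\ell|\le1}\sum_{\ell'}\Bigl|\sum_\ell f_\ell\widetilde B(\ell,\ell')\Bigr|^2\la S^2T^2.
\]
Expand the square. For a column counted by $\nu'_{s,t}(c,c')$, the sum of $|B(\ell,\ell')|$ over the rows with label $s$ is at most $\nu_{s,t}(c+kk'z,c'-kk'z)+\mu_{s,t}(c'-kk'z)/s$. Hence pairs of rows with the same label contribute $\ll\sum(\nu^3+\nu'^3)$, which is acceptable.

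For labels $s_1\ne s_2$, insert $\one_{s\mid u}-1/s=s^{-1}\sum_{0<l<s}e(lu/s)$. The resulting phase is $e(\theta y')$, with $\theta=qk(l_1/s_1+l_2/s_2)$, times unimodular functions of $\ell_1$ and of $\ell_2$. So these pairs contribute at most $\sum_{s_1\ne s_2}(s_1s_2)^{-1}\sum_\theta\|Z\|_\square$, which has mean $\la S^2T^2$.
\end{proof}

Write $\varphi_t=\varphi_t^\sharp+\varphi_t^\flat$, where the constant $\varphi_t^\sharp$ is the average of $\varphi_t$. Write $Z=Z^\sharp+Z^\flat$ accordingly.

\begin{lmm}[Constant terms]\label{lmm:Sharp}
We have $\E\|Z^\sharp\|_\square\la T^2$.
\end{lmm}
\begin{proof}
Let $\Xi_t$ be the sum of $e(\theta y')$ over all columns with label $t$. Then $t|\varphi_t^\sharp|\le|\Xi_t|+S^{-10}\sum_{c'}\mu'_t(c')^3$. By \eqref{eq:Zt} and Lemma \ref{lmm:Third},
\[
\E\|Z^\sharp\|_\square\la S^6\sum_t\E|\Xi_t|+T^2.
\]
So it suffices to prove that $\E|\Xi_t|^2\la S^3T$. For fixed $k',t,v$ we have
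\[
\sum_{0\le i<L}\int_0^1|\Xi_t|^2\,d\eta=\sum_{b'_1,b'_2\in\mathcal{U}'_t(\xi'_t(v))}\ \sum_{\substack{|l|<k'/L\\ qkl\equiv b'_1-b'_2\Mod{k'}}}\Bigl(1-\frac{L|l|}{k'}\Bigr)e(\theta l).
\]
This is non-negative, and it depends on $k$ only modulo $k'$. Its sum over $k\asymp RT$ is therefore $\ll RT/k'$ times its sum over the units $k\Mod{k'}$.

Let $g=(b'_1-b'_2,k')$. The number of units $k$ which solve the congruence is $\phi(g)$ if $(l,k')=g$, and is zero otherwise. We have $\|f\theta\|\ge1/(s_1s_2)$ for every $f\mid k'$. So M\"obius inversion and partial summation show that the sum over $l$ with $(l,k')=g$ is $\la S^2$. Finally, $g=(n_1^*-n_2^*,k')$ with $n_1^*,n_2^*$ in an interval of length $\approx D$, and $D\la k'$ by \eqref{eq:KD}. So the sum of $g$ over $b'_1,b'_2$ is $\la Dk'+D^2\la Dk'$. Altogether $\E|\Xi_t|^2\la S^2D/L\approx S^3T$.
\end{proof}

\begin{lmm}[Oscillating terms]\label{lmm:Flat}
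We have $\E\|Z^\flat\|_\square\la T^2$.
\end{lmm}
\begin{proof}
Write $Z_t=Z_t[\varphi_t^\flat]$. Then
\[
\|Z^\flat\|^4\le\sum_{t_1,t_2,t_3,t_4}\tr\bigl(Z_{t_1}Z_{t_2}^*Z_{t_3}Z_{t_4}^*\bigr).
\]
By \eqref{eq:Zt} each trace is $O(TS^{32})$. The $O(T^2)$ quadruples in which no prime occurs exactly once therefore contribute $O(T^3S^{32})$.

For the other quadruples, expand $\varphi^\flat_t(c')=\sum_{0<l<t}\widehat\varphi_t(l)e(lc'/t)$. This gives
\[
Z_t=\sum_{0<l<t}\widehat\varphi_t(l)\,e\Bigl(\frac{lkk'z}t\Bigr)Z_{t,l}.
\]
Fix $k,k',\eta$. The matrix $Z_{t,l}$ depends only on $\xi_{s_1}(v)$, $\xi_{s_2}(v)$ and $i$. The coefficient $\widehat\varphi_t(l)$ depends only on $\xi'_t(v)$ and $i+\zeta(v)$. The trace is thus a sum of $O(T^4)$ terms, each equal to $O(TS^{32})$ times a summand of the shape in Lemma \ref{lmm:Indep}, with
\[
\vartheta=kk'\Bigl(\frac{l_1}{t_1}-\frac{l_2}{t_2}+\frac{l_3}{t_3}-\frac{l_4}{t_4}\Bigr).
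\]
This is not an integer, because one of the primes occurs exactly once.

We take $P=\lceil T^{100}\rceil$ and check the size condition, using $KL\le R$. If $K\le L$ then $K^4L\le R^{5/2}$. If $K>L$ then $K^2L^3\le R^{5/2}$ and $K^3L\la x^{1/5}R$. Since $q\approx x^{1/2}/(RST)$ and $R\le x^{1/7}T^{-C}$, we have
\[
R^{5/2}+x^{1/5}R\la qT^{2-2C}.
\]
So Lemma \ref{lmm:Indep} applies, and these quadruples contribute $O(T^9S^{32}T^{-20})$ to the mean. Hence $\E\|Z^\flat\|^4\ll T^3S^{32}$.

Let $\mathcal{R}$ be the number of rows with label $s_1$ or $s_2$, so that $\|Z^\flat\|_\square\le\mathcal{R}\|Z^\flat\|$. For each of the $\gg T/\log T$ labels $t$ we have $\mathcal{R}^3\ll T^2\sum_{c'}(\mu_{s_1,t}^3+\mu_{s_2,t}^3)$. Averaging over $t$ and using Lemma \ref{lmm:Third} gives $\E\mathcal{R}^3\la S^4T^3$. By H\"older's inequality, $\E\|Z^\flat\|_\square\la S^{10}T^{7/4}\le T^2$.
\end{proof}

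\begin{proof}[Proof of Proposition \ref{prpstn:Main}]
Lemmas \ref{lmm:Sharp} and \ref{lmm:Flat} verify the hypothesis of Lemma \ref{lmm:Cauchy}. Lemma \ref{lmm:Blocks} then gives \eqref{eq:Target2}, and with Lemma \ref{lmm:GCD} this proves \eqref{eq:Target}.
\end{proof}

\section{Type II estimate near $x^{1/2}$}\label{sec:Bal}

We prove Proposition \ref{prpstn:Bal}. In this section $V=ST$, and $\varrho$ runs over the products $st$ coprime to $q$. We put $D=N/q$ and $Y=M/q$. Then $D\approx Y\approx V$, and $q\ge V^C$ by \eqref{eq:Sizes}. Let $a_\varrho,b_\varrho$ attain the supremum in $\Theta(q\varrho,s)$, and put
\[
W_\varrho(n)=\one_{n\equiv a_\varrho\Mod\varrho}-\one_{n\equiv b_\varrho\Mod\varrho}.
\]
By Cauchy--Schwarz it suffices to show, for $1$-bounded $c_\varrho$, that
\begin{equation}\label{eq:Target3}
\sum_m\psi\Bigl(\frac mM\Bigr)\Bigl|\sum_\varrho c_\varrho\sum_{n\le N}\alpha_n\one_{nm\equiv a_\varrho\Mod q}W_\varrho(nm)\Bigr|^2\la\frac{NV^2}{S^{1/12}}.
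\end{equation}
We will use Poisson summation in the form
\begin{equation}\label{eq:Poisson}
\sum_{n\equiv u\Mod q}\psi\Bigl(\frac nN\Bigr)e(\theta n)=D\sum_{k\in\Z}\widehat\psi\bigl(D(k-q\theta)\bigr)e\Bigl(\frac{ku}q\Bigr).
\end{equation}

We have $W_\varrho(nm)=\varrho^{-1}\sum_{j\Mod\varrho}w_\varrho(j,m)e(jn/\varrho)$, where
\[
w_\varrho(j,m)=\one_{(m,\varrho)=1}\bigl(e(-ja_\varrho\ov m/\varrho)-e(-jb_\varrho\ov m/\varrho)\bigr).
\]
This vanishes when $s\mid j$, because $a_\varrho\equiv b_\varrho\Mod t$. For coprime $\varrho=st$ and $\varrho'=s't'$ put
\[
U_{\varrho,\varrho'}(j,j';u)=\frac1Y\sum_{m\equiv u\Mod q}\psi\Bigl(\frac mM\Bigr)w_\varrho(j,m)w_{\varrho'}(j',m).
\]

\begin{lmm}[Sixth moment]\label{lmm:Sixth}
We have $q^{-1}\sum_{u\Mod q}\sum_{j,j'}|U_{\varrho,\varrho'}(j,j';u)|^6\la S^{-1/2}$.
\end{lmm}
\begin{proof}
The function $U$ is a signed sum of four terms
\[
I(c;u)=\frac1Y\sum_{\substack{m\equiv u\Mod q\\(m,\varrho\varrho')=1}}\psi\Bigl(\frac mM\Bigr)e\Bigl(\frac{c\ov m}{\varrho\varrho'}\Bigr).
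\]
In each of them $c$ runs over the residues modulo $\varrho\varrho'$ as $(j,j')$ varies, and $U=0$ unless $(c,ss')=1$. So it suffices to show that $I(c;u)\la S^{-1/4}$ when $(c,ss')=1$, and that $q^{-1}\sum_u\sum_c|I(c;u)|^4\la1$.

For the first bound we use van der Corput differencing, as in \cite{HB,GR}, with the shifts $m\mapsto m+hqt$ for $h\le S^{1/2}$. The diagonal contributes $O(S^{-1/2})$ to $|I|^2$. In an off-diagonal term the phase modulo $t$ cancels. At a cost $O(Y/T)$ we drop the condition $t\nmid m$, and also the condition $t'\nmid m$ if $t'\mid c$. What remains is a smooth sum of length $Y$ to modulus $f=ss'$ or $ss't'$, and its phase is non-constant modulo each prime dividing $f$. By completion and Weil's bound it is $\la Yf^{-1/2}+f^{1/2}\la Y/S$. Hence $|I|^2\la S^{-1/2}$.

For the fourth moment, write the four variables as $m+qk_i$, with $k_1=0$ and $k_i\ll Y$. By orthogonality, and since $M\ge\varrho\varrho'$, the moment is
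\[
\ll\frac1{Y^3}\sum_{k_2,k_3,k_4\ll Y}\#\bigl\{y\Mod{\varrho\varrho'}:\ov{y+k_1}+\ov{y+k_2}\equiv\ov{y+k_3}+\ov{y+k_4}\bigr\}.
\]
Modulo a prime $p\mid\varrho\varrho'$ there are $O(1)$ solutions, unless $\{k_1,k_2\}\equiv\{k_3,k_4\}$ as multisets. Let $f_1,f_2$ be the products of the primes for which the two possible pairings hold, chosen so that $f_1f_2\mid\varrho\varrho'$, and say $f_1\ge f_2$. There are $O(Y(1+Y/f_1)^2)$ such triples, each with $O(f_1f_2)$ solutions. The moment is therefore $\ll1+V^2/Y^2\la1$.
\end{proof}

For a unit $v\Mod q$ we define a real symmetric matrix $B_v$. It is indexed by the pairs $(\varrho,n)$ with $|n|\le4N$ and $na_\varrho\equiv v\Mod q$. Its entry at $((\varrho_1,n_1),(\varrho_2,n_2))$ is
\[
\one_{(\varrho_1,\varrho_2)=1}\,\psi\Bigl(\frac{n_1}N\Bigr)^{1/2}\psi\Bigl(\frac{n_2}N\Bigr)^{1/2}\sum_{m\equiv a_{\varrho_1}a_{\varrho_2}\ov v\Mod q}\psi\Bigl(\frac mM\Bigr)W_{\varrho_2}(n_1m)W_{\varrho_1}(n_2m).
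\]

\begin{lmm}[Trace bound]\label{lmm:Trace}
We have $q^{-1}\sum_v\tr B_v^6\la V^6S^{-1/2}$.
\end{lmm}
\begin{proof}
Take indices modulo $6$ and write $a_i=a_{\varrho_i}$. Expand each $W$ in additive characters and apply \eqref{eq:Poisson} to each $n_i$. This gives
\[
\tr B_v^6=\sum_{\substack{\varrho_1,\dots,\varrho_6\\(\varrho_i,\varrho_{i+1})=1}}\ \sum_{\substack{j_i\Mod{\varrho_{i+1}}\\ j'_i\Mod{\varrho_{i-1}}}}\ \sum_{k_i\in\Z}e\Bigl(\frac{\kappa v}q\Bigr)\prod_{i=1}^6\frac{DY}{\varrho_i^2}\,\widehat\psi\bigl(D(k_i-q\theta_i)\bigr)U_i,
\]
where
\[
\theta_i=\frac{j_i}{\varrho_{i+1}}+\frac{j'_i}{\varrho_{i-1}},\qquad\kappa=\sum_ik_i\ov{a_i},\qquad U_i=U_{\varrho_{i+1},\varrho_i}(j_i,j'_{i+1};a_ia_{i+1}\ov v).
\]
Note that $DY/\varrho_i^2\approx1$.

Expanding $w_\varrho w_{\varrho'}$ in additive characters of $m$ and applying Poisson summation shows that $U_i$ is a linear combination of the functions $e(l\ov v/q)$, with coefficients of total size $V^{O(1)}$. By the bound for Kloosterman sums, the terms with $(\kappa,q)\le V^4$ contribute $\ll V^{O(1)}q^{-1/3}\ll1$ to the average over $v$.

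It remains to treat the terms with $g\mid\kappa$, for each divisor $g>V^4$ of $q$. We use $\prod_i|U_i|\le\sum_i|U_i|^6$, and by symmetry we need only consider $|U_1|^6$. This depends only on $\varrho_1,\varrho_2,j_1,j'_2$ and $v$. Since $\widehat\psi\ge0$, the sum over the other $j_i,j'_i$ and over all the $k_i$ is
\begin{equation}\label{eq:Count}
\frac1g\sum_{\substack{u\Mod q\\ gu\equiv0\Mod q}}\ \sum_{j,j',k}\ \prod_{i=1}^6\widehat\psi\bigl(D(k_i-q\theta_i)\bigr)e\Bigl(\frac{uk_i\ov{a_i}}q\Bigr).
\end{equation}
The sums over $(j'_1,k_1)$ and over $(j_2,k_2)$ are each $\ll1+V/D\la1$. For $3\le i\le6$ we apply \eqref{eq:Poisson} in reverse, and find that the sum over $(j_i,j'_i,k_i)$ is $\la V\mathcal{N}_i(u)$, where
\[
\mathcal{N}_i(u)=\#\bigl\{|n|\le4N:\ n\equiv u\ov{a_i}\Mod q,\ \varrho_{i-1}\mid n,\ \varrho_{i+1}\mid n\bigr\}\la1.
\]
So \eqref{eq:Count} is $\la V^4g^{-1}\sum_u\prod_{i=3}^6\mathcal{N}_i(u)$, uniformly in $j_1,j'_2$. By Lemma \ref{lmm:Sixth} it suffices to show that
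\[
\frac1g\sum_{\substack{u\Mod q\\ gu\equiv0\Mod q}}\ \sum_{\varrho_1,\dots,\varrho_6}\ \prod_{i=3}^6\mathcal{N}_i(u)\la V^2.
\]
The term $u\equiv0$ gives $\la V^6/g\le V^2$. If $u\not\equiv0$, every $n$ counted is non-zero. Given $\varrho_{i-1}$ and $\varrho_i$ there are $\la1$ choices of $n$, and then $\la1$ choices of its divisor $\varrho_{i+1}$. Thus $\varrho_2,\varrho_3$ determine the other four moduli up to $\la1$ choices, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Bal}]
Expand the square in \eqref{eq:Target3} as a sum over $\varrho,n,\varrho',n',m$. There are $O(V^2/S)$ pairs with $(\varrho,\varrho')>1$. Each contributes $\la N$, since $n$ determines $m$, and then $n'$, up to $\la1$ choices.

For the coprime pairs put $v\equiv a_\varrho a_{\varrho'}\ov m\Mod q$. The congruences modulo $q$ become $na_{\varrho'}\equiv n'a_\varrho\equiv v$, so $(\varrho',n)$ and $(\varrho,n')$ are indices of $B_v$. These terms sum to $\sum_v\langle B_vf,f\rangle$, where
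\[
f(\varrho,n)=\ov{c_\varrho}\,\alpha_n\,\psi(n/N)^{-1/2}
\]
for $1\le n\le N$, and $f(\varrho,n)=0$ otherwise. For each $v$ we have $\|f\|_2^2\ll VD$. By H\"older's inequality and Lemma \ref{lmm:Trace},
\[
\Bigl|\sum_v\langle B_vf,f\rangle\Bigr|\ll VD\sum_v\|B_v\|\la VD\cdot qVS^{-1/12}=NV^2S^{-1/12}.
\]
This proves \eqref{eq:Target3}, and completes the proof of Theorem \ref{thrm:Main}.
\end{proof}

\end{document}
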